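# Infinitely many self-similar blow-up profiles for the focusing nonlinear Schrödinger and complex Ginzburg–Landau equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the focusing nonlinear Schrödinger equation on $\mathbb R^d$ has infinitely many smooth radial self-similar blow-up profiles whenever its critical exponent satisfies $0<s<\sqrt d$. This covers the whole intercritical range in every dimension, the energy-critical case, and every mass-supercritical power when $d\le4$. It proves the existence assertion in a conjecture of Dahne and Figueras. The profiles have strictly decreasing modulus, and they continue to branches of profiles of the complex Ginzburg–Landau equation. The proof uses no computer assistance.

## 1. Introduction

Consider the complex Ginzburg–Landau (CGL) equation
$$
i\Psi_t+(1-i\epsilon)\Delta\Psi+(1+i\delta)|\Psi|^{2\sigma}\Psi=0,\qquad x\in\mathbb R^d. \tag{1}
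$$
For $\epsilon=\delta=0$ it is the focusing nonlinear Schrödinger (NLS) equation. Its critical exponent is
$$s=\frac d2-\frac1\sigma .$$
For $\kappa>0$, the function
$$\Psi=(-2\kappa t)^{-\frac12(\frac1\sigma+\frac i\kappa)}\,Q\big(|x|/\sqrt{-2\kappa t}\big)$$
solves (1) for $t<0$ if
$$
(1-i\epsilon)\Big(Q_{rr}+\frac{d-1}rQ_r\Big)+i\kappa\Big(rQ_r+\frac Q\sigma\Big)-Q+(1+i\delta)|Q|^{2\sigma}Q=0. \tag{2}
$$
A *profile* is a solution of (2) that is smooth as a radial function on $\mathbb R^d$ and satisfies, for some $c_\infty\neq0$,
$$
Q=c_\infty r^{-\frac1\sigma-\frac i\kappa}\big(1+O(r^{-2})\big),\qquad Q_r=O(r^{-\frac1\sigma-1})\qquad(r\to\infty). \tag{3}
$$
For $s<1$, profiles belong to $\dot H^1\cap L^{2\sigma+2}$. We call a profile *monotone* if $|Q|>0$ and $\partial_r|Q|<0$ for all $r>0$.

### Previous results

Budd, Chen and Russell [BCR] and Plecháč and Šverák [PS] found numerically what appears to be an infinite sequence of profiles. See [YRZ] for numerics that include $s\ge1$. The rigorous results known to us are of two kinds.

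* **Near the mass-critical case.** Kopell and Landman [KL] and Rottschäfer and Kaper [RK] treated the cubic NLS equation with real dimension close to $2$. Rottschäfer [R] obtained related results for CGL. Bahri, Martel and Raphaël [BMR] constructed one NLS profile in each dimension for $0<s\ll1$.
* **At specific parameters, with computer assistance.** Donninger and Schörkhuber [DS] constructed one NLS profile for $(d,\sigma)=(3,1)$. Donninger and Lichtnecker [DL] extended this to $\sigma$ near $1$. Dahne and Figueras [DF] constructed eight NLS profiles and eight CGL branches for $(d,\sigma)=(1,2.3)$. For $(3,1)$ they constructed two NLS profiles and segments of four CGL branches. See also Dahne and Šverák [DSv].

A preprint of Troy [T] concerns an integral zero-energy condition for $(3,1)$; we do not use it. Profiles for the hydrodynamic formulation of the focusing equation were studied in [CGSS], and profiles for certain defocusing equations in [BCGS].

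Conjecture 1.1 of [DF] states that for $0<s<1$ the NLS equation has a countable family of profiles, of which the first is monotone and stable and the others are unstable. To our knowledge, infinitely many profiles were not known for any $(d,\sigma)$, and for general $s\in(0,1)$ not even one was known.

### The new result

**Theorem 1.** *Let $d\ge1$ be an integer, let $\sigma>0$, and assume $0<s<\sqrt d$.*

**(A)** *There are numbers $\kappa_1>\kappa_2>\cdots\to0$, with $\limsup_{j\to\infty}j\kappa_j>0$, such that (2) with $\epsilon=\delta=0$ and $\kappa=\kappa_j$ has a monotone profile $Q_j$. Uniformly in $r\ge0$,*
$$|Q_j(r)|=\rho_0(\kappa_jr)\big(1+O(\kappa_j^2)\big),$$
*where $\rho_0$ is the positive function constructed in Section 3, with $\rho_0(0)=1$.*

**(B)** *Given $(\epsilon_1,\delta_1)\in\mathbb R^2$, the sequence in (A) can be chosen so that every $Q_j$ starts a branch of CGL profiles. More precisely, there are $\lambda_j>0$ such that, for $0\le\lambda<\lambda_j$, equation (2) with $(\epsilon,\delta)=\lambda(\epsilon_1,\delta_1)$ has a monotone profile $Q_{j,\lambda}$ with $\kappa=\kappa_j(\lambda)$. The functions $\kappa_j(\lambda)$ and $Q_{j,\lambda}(0)$ are continuous in $\lambda$, and $(\kappa_j(0),Q_{j,0})=(\kappa_j,Q_j)$.*

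The hypothesis holds whenever $0<s\le1$. Since $s<d/2$, it also holds for every $\sigma>2/d$ when $d\le4$. Different values of $\kappa$ give solutions that are not related by the symmetries of (1), because $\Psi(x,t)\to c_\infty|x|^{-1/\sigma-i/\kappa}$ as $t\uparrow0$.

In particular, the counts eight and two in [DF] both become infinite, and monotonicity does not single out a profile. For $\delta=0$, the number of CGL profiles tends to infinity as $\epsilon\downarrow0$.

We do not address stability, and we do not prove that the set of *all* profiles is countable. Our branches are local in $\lambda$, whereas [DF] follows its finitely many branches over explicit parameter ranges.

### Idea of the proof

As $h=\kappa\to0$, equation (2) becomes a fast oscillator driven by a slowly varying limit profile. Condition (3) says that no oscillation is excited.

A linear model is $h^2\phi''+\phi=g(\zeta)$, $\phi'(0)=0$, with $g$ even, real and decaying. Put $z=1/h$. A non-oscillating solution exists exactly when
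$$\mu(z)=-iz\int_0^\infty e^{iz\zeta}g(\zeta)\,d\zeta$$
is real. Suppose that $g$ is also holomorphic and bounded near $0$ and in sectors around both axes. The same integral along the imaginary axis then gives a function $\tilde\mu(z)$ that is real for real $z$. The difference $\mu-\tilde\mu$ decays exponentially in a whole quadrant of the $z$-plane. A positivity argument of Pringsheim–Landau type then prevents $\operatorname{Im}\mu$ from being eventually positive or eventually negative.

We carry out this argument for the nonlinear problem. The exponentially small quantity $\operatorname{Im}\mu$ is never computed. The hypothesis $s<\sqrt d$ is used only to continue the limit profile along the imaginary axis.

**Conventions.** We write $\langle\zeta\rangle=\max(1,|\zeta|)$ and $\mathbb D_R=\{|\zeta|<R\}$. Constants $c,C>0$ may depend on $d,\sigma,\epsilon_1,\delta_1$, and on the order of a weight or Taylor coefficient when one is present.

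## 2. Hydrodynamic variables

Put $h=\kappa$ and $y=hr$. For nonvanishing $Q$, write
$$\rho=|Q|,\qquad n=\rho^{2\sigma},\qquad hQ_y/Q=\alpha+i\theta,$$
so that $\alpha=h\rho_y/\rho$. With $\operatorname{div}g=g_y+(d-1)g/y$, set
$$X=h\operatorname{div}\alpha+\alpha^2-\theta^2,\qquad Y=h\operatorname{div}\theta+2\alpha\theta.$$
Dividing (2) by $Q$ and taking real and imaginary parts gives
$$
X+\epsilon Y-y\theta-1+n=0,\qquad Y-\epsilon X+y\alpha+\frac h\sigma+\delta n=0. \tag{4}
$$

Define $w=\theta-\epsilon\alpha$, $v=y/2+w$ and $J=y^{d-1}\rho^2v$. Then
$$
h^2\frac{\Delta_y\rho}\rho=X+\theta^2,\qquad hv\frac{J_y}J=\frac{hd}2+y\alpha+Y-\epsilon X-\epsilon(\alpha^2+\theta^2).
$$
Subtract $\epsilon$ times the second equation in (4) from the first, and keep the second. This shows that (4) is equivalent to
$$
h^2\frac{\Delta_y\rho}{\rho}=v^2-\frac{y^2}4+1-n+W_1,\qquad v\frac{J_y}J=s-\frac{W_2}h, \tag{5}
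$$
where
$$
\begin{aligned}
W_1&=\epsilon\alpha(2w+\epsilon\alpha)+\frac{\epsilon}{1+\epsilon^2}\Big(2y\alpha+\frac h\sigma+\delta n-\epsilon(yw+1-n)\Big),\\
W_2&=\epsilon\big(\alpha^2+(w+\epsilon\alpha)^2\big)+\delta n .
\end{aligned}
$$
Conversely, a real solution $(\rho,v)$ of (5) with $\rho>0$ gives the solution $Q=\rho\exp\big(\frac ih\int_0^y\theta\big)$ of (2).

System (5) is holomorphic in all its variables, and we will use it for complex values of them.

## 3. The limit profile

Dropping $h^2\Delta_y\rho/\rho$, $W_1$ and $W_2$ from (5) gives
$$
n_0=1+v_0^2-\frac{y^2}4,\qquad v_0\,\partial_y\log(y^{d-1}\rho_0^2v_0)=s,\qquad n_0=\rho_0^{2\sigma}. \tag{6}
$$
Introduce $D=y\partial_y$ and
$$
u=\frac y{2v_0},\qquad \Omega^2=4v_0^2+2\sigma n_0,\qquad a=\frac{2\sigma n_0}{\Omega^2},\qquad q=(u^2-1)+(d-2su).
$$
We use the first equation of (6) to define $n_0=1+v_0^2(1-u^2)$. Differentiating it gives $Dn_0=2v_0^2(1-u^2-Du/u)$. The second equation of (6) reads $Dn_0/(\sigma n_0)=2su-d+Du/u$. As long as $n_0\Omega\ne0$, it is therefore equivalent to
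$$
\frac{Du}u=(1-a)(1-u^2)+a(d-2su), \tag{7}
$$
and it implies
$$
\frac{Dn_0}{n_0}=-\sigma(1-a)q. \tag{8}
$$

**Near the origin.** In the variable $x=y^2$, equation (7) has the form $xu_x=H(x,u)$, with $H(0,u)=\frac12u(d-2su)$. Put $u_0=d/(2s)>1$. The function $H$ is holomorphic near $(0,u_0)$, it vanishes there, and $H_u(0,u_0)=-d/2$ is not a positive integer.

By the Briot–Bouquet theorem [H, §11.1], these conditions give a unique holomorphic solution with $u(0)=u_0$. Its Taylor coefficients are real, and
$$u=u_0+u_1y^2+\cdots,\qquad (d+2)u_1=\frac{1-u_0^2}{2\sigma u_0}<0.$$
We take $\rho_0(0)=1$ and $\Omega(0)=\sqrt{2\sigma}$.

**The positive real axis.** While $n_0>0$ we have $0<a<1$. By (7), $Du>0$ at $u=1$ and $Du<0$ at $u=u_0$. Hence $1<u<u_0$ and $q\asymp1$. By (8), $n_0$ decreases and cannot vanish at finite $y$. The solution is therefore global, with $0<n_0<1$ and $\Omega\asymp\langle y\rangle$.

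As $y\to\infty$, both $a$ and $u^2-1=(1-n_0)/v_0^2$ are $O(y^{-2})$. Since $\sigma(d-2s)=2$, equation (8) gives $Dn_0/n_0=-2+O(y^{-2})$. Using also $1-a=4v_0^2/\Omega^2$, we obtain
$$
n_0\asymp\langle y\rangle^{-2},\qquad -\frac{D\rho_0}{\rho_0}\asymp\frac{y^2}{\langle y\rangle^2}\qquad(y>0). \tag{9}
$$

**The positive imaginary axis.** Here $u$ is real and $v_0^2<0$. Put $m=-2v_0^2/(\sigma n_0)$, so that
$$\Omega^2=2\sigma n_0(1-m),\qquad a=\frac1{1-m}.$$
For small $|y|$ we have $u>u_0$ and $0<m<1$. While these inequalities hold, $n_0=1+|v_0|^2(u^2-1)>1$ and
$$
m(u^2-1)=\frac2\sigma\,\frac{n_0-1}{n_0}<d-2s. \tag{10}
$$
Equations (7) and (8) give
$$
Du=au\big[m(u^2-1)+d-2su\big],\qquad Dm=2am\,g(u,m),
$$
where $g(u,m)=2su-d+1-m(u^2+\sigma q/2)$.

Thus $Du>0$ at $u=u_0$. By (10), $Du<0$ at $u=u_*:=(d-s)/s>u_0$. Hence $u_0<u<u_*$. We now bound $m$ away from $1$.

* If $s\le1$, then (10) gives
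$$m<\frac{d-2s}{u_0^2-1}=\frac{4s^2}{d+2s}<s\le1 .$$
* If $1<s<\sqrt d$, put $m_*=s^2/d<1$. The quadratic $g(\cdot,m_*)$ is concave, and direct substitution gives
$$g(u_*,m_*)=0,\qquad \partial_ug(u_*,m_*)=\frac{\sigma s(s-1)(d-s)}d>0.$$
So $g(u,m_*)<0$ for $u<u_*$, and $m$ never reaches $m_*$.

In both cases the solution is global on the imaginary axis. There $1\le a\le C$, $n_0\asymp\langle y\rangle^2$, and $\Omega$ is positive with $\Omega\asymp\langle y\rangle$.

**The variable $\zeta$.** Put
$$\zeta=\int_0^y\Omega\,dy,\qquad \ell=\frac{\zeta}{y\Omega}.$$
This change of variable is biholomorphic near $0$ and maps each of the two half-axes onto itself. On both half-axes, $\ell$ is positive, $\ell\asymp1$, and $\langle\zeta\rangle\asymp\langle y\rangle^2$.

From now on a prime denotes $d/d\zeta$. Define
$$
\beta=\frac{1-a}2,\qquad k=\frac{s\zeta}{v_0\Omega}=2su\ell,\qquad p=\Big(\log\big[(y/\zeta)^{d-1}\rho_0^2\Omega\big]\Big)',\qquad V=\frac{\Delta_y\rho_0}{\Omega^2\rho_0}.
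$$
These functions are holomorphic near $0$, with $k(0)=d$ and $\beta=O(\zeta^2)$. The functions $y,v_0,p$ are odd in $\zeta$, and $\rho_0,\Omega,a,k,V$ are even. All have real Taylor coefficients.

**Lemma 2.** *There are $\eta\in(0,\pi/16)$ and $R_0\in(0,1)$ such that all these functions extend holomorphically to $\mathcal D=\mathbb D_{R_0}\cup\Sigma_{\rm re}\cup\Sigma_{\rm im}$, where*
$$\Sigma_{\rm re}=\{|\arg\zeta|<2\eta\},\qquad \Sigma_{\rm im}=\{|\arg\zeta-\pi/2|<2\eta\}.$$
*Let $\omega=\langle\zeta\rangle^{-1}$ on $\Sigma_{\rm re}$ and $\omega=1$ on the rest of $\mathcal D$. Then on $\mathcal D$,*
$$|\Omega|^2\asymp\langle\zeta\rangle,\qquad |y|+|v_0|\le C|\Omega|,\qquad |k|+|p|+|\beta/\zeta|\le C,$$
$$|a|+|a'|+|V|+|\rho_0'/\rho_0|\le C\omega,\qquad |v_0-y/2|\le C|\Omega|\omega,\qquad |n_0|\le C|\Omega|^2\omega^2.$$
*Moreover, $\operatorname{Re}(ka)\ge c$ on $\Sigma_{\rm im}$ and on $\Sigma_{\rm re}\cap\{|\zeta|\le1\}$.*

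*Proof.* We have
$$\frac{D\Omega}\Omega=(1-a)\frac{Dv_0}{v_0}+\frac a2\,\frac{Dn_0}{n_0}.$$
Together with (7) and (8), this shows that the logarithmic $D$-derivatives of $u,y,v_0,\rho_0,\Omega,a$ are polynomials in $(u,a)$. Also $\zeta\partial_\zeta=\ell D$ and $\zeta\ell'=\ell-\ell^2(1+D\Omega/\Omega)$. So $(u,a,\ell)$ solves an autonomous polynomial system in the variable $\log\zeta$.

This solution is bounded on the lines $\operatorname{Im}\log\zeta=0$ and $\operatorname{Im}\log\zeta=\pi/2$. By the local existence theorem it extends boundedly to strips of fixed width around them. For small $\eta$, its values in the two sectors differ by $O(\eta)$ from its values at the point of the axis with the same modulus. This gives the bounds on $k$ and $\operatorname{Re}(ka)$, and also $|1+u|\ge1$.

The logarithmic derivatives of $y,v_0,\rho_0,\Omega,a$ with respect to $\log\zeta$ are bounded. Hence these functions extend without zeros, with moduli comparable to their moduli on the axes. For the same reason, $a'$, $p$ and $\rho_0'/\rho_0$ are $O(1/|\zeta|)$.

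Since $y^2\Delta_y\rho_0/\rho_0$ is a polynomial in $(u,a)$, we have $V=O(|\zeta|^{-2})$. Finally, $v_0-y/2=(n_0-1)/(v_0(1+u))$. These facts, the estimates on the axes, and holomorphy at $0$ give all the stated bounds. ∎

## 4. Solutions along complex rays

### 4.1 The perturbation system

We now let $z=1/h$ range over
$$\mathcal H=\{|z|>T,\ -\eta/2<\arg z<\pi/2+\eta/2\},$$
where $T$ is a large constant. We set
$$(\epsilon,\delta)=h^3\tau\,(\epsilon_1,\delta_1),\qquad \tau\in\mathbb C,\quad|\tau|\le1.$$
Write
$$\rho=\rho_0e^\phi,\qquad v=v_0e^\psi,\qquad \chi=2\phi+\psi,\qquad \xi=h\phi'.$$
Our unknown is $Z=(\phi,\xi,\chi)$, and $\psi$ always means $\chi-2\phi$. Let
$$L=1+h^2\Big(\partial_\zeta^2+\frac{d-1}\zeta\partial_\zeta\Big).$$
We have
$$\frac{\Delta_y\rho}\rho=\Omega^2\Big[V+\phi''+\Big(\frac{d-1}\zeta+p\Big)\phi'+\phi'^2\Big].$$
Subtracting (6) from (5) therefore gives
$$
L\phi-\beta\chi=G_1,\qquad \zeta\chi'+k\psi=kG_2,\qquad \xi=h\phi', \tag{11}
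$$
where
$$
\begin{aligned}
G_1&=-h^2V-hp\xi-\xi^2-\frac a{2\sigma}(e^{2\sigma\phi}-1-2\sigma\phi)+\frac{\beta}2(e^{2\psi}-1-2\psi)+\frac{W_1}{\Omega^2},\\
G_2&=e^{-\psi}-1+\psi-\frac{e^{-\psi}W_2}{sh}.
\end{aligned}
$$
In $W_1$ and $W_2$ we substitute $\alpha=\Omega(h\rho_0'/\rho_0+\xi)$, $w=v_0e^\psi-y/2$ and $n=n_0e^{2\sigma\phi}$. Thus $G=(G_1,G_2)$ is a holomorphic function of $(\zeta,Z,h,\tau)$.

We use the pointwise norm
$$|Z|_\zeta=|\phi|+\frac{|\xi|+|\psi|}{\omega(\zeta)}.$$
If $|Z|_\zeta\le1$, Lemma 2 gives
$$
|\alpha|+|w|\le C|\Omega|\omega,\qquad |n|\le C|\Omega|^2\omega^2. \tag{12}
$$
Since $|\Omega|^2\omega\ge c$, it follows that
$$|W_1|\le C|h^3\tau|\,|\Omega|^2\omega,\qquad |W_2|\le C|h^3\tau|\,\langle\zeta\rangle\omega^2.$$

Suppose that $|\tau|\langle\zeta\rangle\omega\le1$. This is automatic on $\Sigma_{\rm re}$ and for $|\zeta|\le1$. Then $|G|\le C|h|^2\omega$ whenever $|Z|_\zeta\le2|h|$. By Cauchy's estimate, for $|Z|_\zeta,|\hat Z|_\zeta\le|h|$,
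$$
|G(Z)|\le C|h|^2\omega,\qquad |G(Z)-G(\hat Z)|\le C|h|\,\omega\,|Z-\hat Z|_\zeta. \tag{13}
$$

### 4.2 The linear problem

Call a ray $\arg\zeta=\gamma$ in $\Sigma_{\rm re}\cup\Sigma_{\rm im}$ *admissible* for $z$ if
$$\vartheta:=\gamma+\arg z\in(\eta/2,\ \pi-\eta/2).$$
The rays $\gamma=\eta$ and $\gamma=\pi/2-\eta$ are admissible for all $z\in\mathcal H$. For real $z\in\mathcal H$, every ray in $\Sigma_{\rm im}$ is admissible.

Rays include their endpoint $0$. For continuous functions on a ray, put
$$\|g\|_j=\sup\frac{|g|}{\omega\langle\zeta\rangle^j}.$$
We take $j=0$ in $\Sigma_{\rm re}$, and allow any fixed integer $j\ge0$ in $\Sigma_{\rm im}$.

Identify functions on an admissible ray with radial functions of $x\in\mathbb R^d$, where $|x|=|z\zeta|$. Then $L=1+e^{-2i\vartheta}\Delta_x$ and $|\nabla_xg|=|hg'|$. The inverse $L^{-1}$ is convolution with a multiple $K$ of the Helmholtz kernel with wave number $e^{i\vartheta}$. This kernel and its gradient are locally integrable and decay exponentially at the rate $\sin\vartheta$. Hence, for some $\nu>0$ and uniformly in admissible $\vartheta$,
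$$
\int K\,dx=1,\qquad\int(|K|+|\nabla K|)e^{\nu|x|}\,dx\le C. \tag{14}
$$
Translation by $x$ changes our weights by a factor at most $(1+|x|)^{j+1}$. So (14) and the mean value theorem give
$$
\begin{aligned}
\|L^{-1}g\|_j+\|h(L^{-1}g)'\|_j&\le C\|g\|_j,\\
\|L^{-1}g-g\|_j+\|h(L^{-1}g)'\|_j&\le C|h|\,\|g'\|_j .
\end{aligned} \tag{15}
$$
The function $L^{-1}g$ is radial and $C^1$ on $\mathbb R^d$, with continuous Laplacian. It is therefore $C^2$ along the ray, with derivative zero at the origin.

**Lemma 3.** *For $|z|$ large, depending on $j$, and on any admissible ray, there is a linear operator $\mathcal G$ such that $Z=\mathcal G(H_1,H_2)$ solves*
$$L\phi-\beta\chi=H_1,\qquad \zeta\chi'+k\psi=kH_2,\qquad\xi=h\phi',\qquad\phi'(0)=0,$$
*and $|Z|_\zeta\le C\langle\zeta\rangle^j\|H\|_j$.*

*Proof.* Let $Sg$ be the solution of $\zeta\chi'+ka\chi=kg$ that is bounded at $0$:
$$
Sg(\zeta)=\int_0^1\exp\Big(-\int_t^1(ka)(t'\zeta)\frac{dt'}{t'}\Big)(kg)(t\zeta)\,\frac{dt}t .
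$$
We claim that $|Sg|\le C\langle\zeta\rangle^j\|g\|_j$. On $\Sigma_{\rm im}$, and for $|\zeta|\le1$, this follows from $\operatorname{Re}(ka)\ge c$. On the rest of $\Sigma_{\rm re}$ it follows from Gronwall's inequality, because $|ka|\le C\omega$ and $\omega/|\zeta|$ is integrable at infinity.

The differential equation now gives $\|\zeta(Sg)'\|_j\le C\|g\|_j$. Since $|\beta'|\le C\omega$ and $|\beta/\zeta|\le C$, we obtain
$$
\|(\beta Sg)'\|_j\le C\|g\|_j. \tag{16}
$$

Put $f=\phi-\beta\chi$, so that $\psi=a\chi-2f$. The system is solved by $\chi=S(2f+H_2)$ and $\phi=f+\beta\chi$, provided that
$$f=(L^{-1}-1)\big(\beta S(2f+H_2)\big)+L^{-1}H_1.$$
By (15) and (16), the operator $(L^{-1}-1)\beta S$ has norm $O(|h|)$. A Neumann series gives a solution with $\|f\|_j\le C\|H\|_j$. The bounds for $\phi$ and $\psi$ follow, since $|a|\le C\omega$. The bound for $\xi$ follows from $\phi=L^{-1}(\beta\chi+H_1)$, (15) and (16). ∎

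**Holomorphic dependence.** Parametrize a ray by $\zeta=br$, $r\ge0$, with $b$ complex. Then $L=1+(zb)^{-2}\Delta_r$, and the kernel of $L^{-1}$ depends holomorphically on $zb$. The coefficients in $S$ and $G$ depend holomorphically on $b$. The Neumann series above and the Picard iterations below converge locally uniformly. For each fixed $r$, their limits are therefore holomorphic in $(z,\tau,b)$. As functions of $\zeta$, they depend on $b$ only through $\arg b$.

### 4.3 The ray near the real axis

On the ray $\arg\zeta=\eta$, Lemma 3 and (13) show that $Z\mapsto\mathcal G\,G(Z)$ is a contraction of the ball $\sup|Z|_\zeta\le|h|$. Its fixed point $Z^{\rm re}$ solves (11) and satisfies
$$
|Z^{\rm re}|_\zeta\le C|h|^2. \tag{17}
$$
Define
$$\mu(z,\tau)=\phi^{\rm re}(0)=\sum_{j\ge0}\mu_j(z)\tau^j.$$
This function is holomorphic for $z\in\mathcal H$ and $|\tau|<1$.

### 4.4 Rays near the imaginary axis

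On $\Sigma_{\rm im}$, estimate (13) requires $|\tau|\le1/\langle\zeta\rangle$. We therefore solve (11) there only to finite order in $\tau$. For the NLS equation only the order zero is needed.

Fix $N\ge0$ and an admissible ray in $\Sigma_{\rm im}$. Let $|z|>T_N$, where $T_N\ge T$ is large. We construct $Z_0,\dots,Z_N$ with
$$
|Z_j|_\zeta\le C|h|^2\langle\zeta\rangle^j. \tag{18}
$$
Let $Z_0$ be the fixed point of $\mathcal G\,G(\,\cdot\,;\tau=0)$, obtained as in §4.3.

Given $Z_0,\dots,Z_{j-1}$, let $H^{(j)}$ be the coefficient of $\tau^j$ in
$$G(Z_0+\tau Z_1+\dots+\tau^{j-1}Z_{j-1};\tau).$$
By (13) and (18), this function is $O(|h|^2)$ for $|\tau|\le1/\langle\zeta\rangle$. Cauchy's estimate gives $\|H^{(j)}\|_j\le C|h|^2$. Since $\partial_ZG(Z_0;0)=O(|h|)$, a Neumann series solves
$$Z_j=\mathcal G\big(\partial_ZG(Z_0;0)Z_j+H^{(j)}\big),$$
and (18) holds.

By construction, $Z^{[N]}=\sum_{j\le N}\tau^jZ_j$ solves (11) with $G(Z^{[N]};\tau)$ replaced by its Taylor polynomial of degree $N$ in $\tau$.

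Let $\tilde\mu_j(z)=\phi_j(0)$, computed on the ray $\arg\zeta=\pi/2-\eta$. This function is holomorphic for $z\in\mathcal H$ with $|z|>T_N$.

**Lemma 4.** *If $z>T_N$ is real, then $\tilde\mu_j(z)$ is real for $0\le j\le N$.*

*Proof.* Carry out the construction on the ray through $b\in\Sigma_{\rm im}$. The value $\phi_j(0)$ is holomorphic in $b$ and depends only on $\arg b$. It is therefore constant, and we may take $b=i$.

On the imaginary axis, the even coefficient functions are real and the odd ones are purely imaginary. Also $L=1-\Delta_x$. Consider the class of $Z$ with $\phi,\chi$ real and $\xi$ purely imaginary. For such $Z$, the quantities $\alpha$ and $w$ are purely imaginary, so $G(Z;\tau)$ is real for real $\tau$. The operator $\mathcal G$ maps real data into this class. All iterates, and hence all $Z_j$, belong to the class. ∎

## 5. The two constructions are exponentially close

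Fix $R\in(0,R_0)$ so small that $|k|\le2\operatorname{Re}k$, $\operatorname{Re}k\ge1/2$ and $|\beta|\le1/64$ on $\mathbb D_R$. Lemma 6 imposes one further smallness condition on $R$.

Let $\mathcal Ag$ be the bounded solution of $\zeta\chi'+k\chi=kg$. It is given by the formula for $S$, with $ka$ replaced by $k$. The operator $\mathcal A$ preserves holomorphy and evenness, and
$$
|\mathcal Ag(\zeta)|\le2\sup_{[0,\zeta]}|g|. \tag{19}
$$

On a disc centred at $0$, or on a radius of such a disc, call $Z$ a *solution with error $E$* if $\xi=h\phi'$, $\phi'(0)=0$, $|Z|_\zeta\le|h|$, and
$$|L\phi-\beta\chi-G_1(Z)|\le E,\qquad |\chi-\mathcal A(2\phi+G_2(Z))|\le E.$$

The next lemma uses the standard iteration on shrinking domains, as in Neishtadt [N].

**Lemma 5.** *For $z\in\mathcal H$ and $|\tau|<1$, there is a holomorphic solution $Z^\circ$ with error $Ce^{-c|z|}$ on $|\zeta|\le R/2$. It satisfies $|Z^\circ|_\zeta\le C|h|^2$, and $\phi^\circ,\chi^\circ$ are even.*

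*Proof.* For even holomorphic pairs $U=(\phi,\chi)$, put
$$\|U\|_{(r)}=\sup_{\mathbb D_r}|\phi|+\tfrac1{16}\sup_{\mathbb D_r}|\chi|,$$
$$\Phi(U)=\big(\beta\chi-(L-1)\phi+G_1,\ \mathcal A(2\phi+G_2)\big),$$
where $G$ is evaluated at $(\phi,h\phi',\chi)$. Evenness gives $|\phi'(\zeta)/\zeta|\le\sup_{[0,\zeta]}|\phi''|$.

Let $B\ge1$, and let $U,\hat U$ have norm at most $|h|/32$. Cauchy's estimate, (13) and (19) give
$$\|\Phi(U)-\Phi(\hat U)\|_{(r-B|h|)}\le\Big(\frac14+\frac{2d}{B^2}+C|h|\Big)\|U-\hat U\|_{(r)}.$$
Fix $B$ so that the factor is at most $1/2$ for small $|h|$.

Let $U_0=0$ and $U_{j+1}=\Phi(U_j)$. By induction,
$$\|U_{j+1}-U_j\|_{(R-jB|h|)}\le C|h|^22^{-j}.$$
In particular, all iterates are $O(|h|^2)$. Stop at $j=\lfloor R|z|/(4B)\rfloor$. The errors of $U_j$ are, up to sign, the components of $U_{j+1}-U_j$, and these are exponentially small. ∎

**Lemma 6.** *Any two solutions $Z,\hat Z$ with error $E$ on the segment $|\zeta|\le R/2$ of an admissible ray satisfy*
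$$|\phi(0)-\hat\phi(0)|\le C(E+e^{-c|z|}).$$

*Proof.* Regard $g=\phi-\hat\phi$ as a function on the ball $|x|\le\Lambda:=R|z|/2$. Put
$$P=\sup e^{-\nu|x|}(|g|+|\nabla g|),\qquad P_1=\sup e^{-\nu|x|}|\chi-\hat\chi|.$$
By (13) and (19),
$$P_1\le4P+C|h|(P+P_1)+2E,$$
so $P_1\le5P+3E$. Since $\beta=O(R^2)$, it follows that
$$e^{-\nu|x|}|Lg|\le C(R^2+|h|)P+CE.$$

Let $\Theta$ be a cutoff that equals $1$ for $|x|\le\Lambda-1$, is supported in $|x|<\Lambda$, and has uniformly bounded derivatives. Then $\Theta g=K*L(\Theta g)$. On the shell $\Lambda-1\le|x|\le\Lambda$ we use the bound $|g|+|\nabla g|\le1$. By (14),
$$P\le C(R^2+|h|)P+CE+Ce^{-\nu\Lambda},$$
with $C$ independent of $R$. Choose $R$ small and then $T$ large, and absorb the first term. ∎

Applying Lemma 6 to $Z^{\rm re}$ and $Z^\circ$ gives
$$
|\mu(z,\tau)-\phi^\circ(0)|\le Ce^{-c|z|}. \tag{20}
$$

**Proposition 7.** *For each $N\ge0$ there are $C_N,c_N>0$ such that, for $z\in\mathcal H$ with $|z|>T_N$,*
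$$|\mu_N(z)-\tilde\mu_N(z)|\le C_Ne^{-c_N|z|}.$$

*Proof.* Let $|\tau|\le1/2$. On the segment $|\zeta|\le R/2$ of the ray $\arg\zeta=\pi/2-\eta$, the function $Z^{[N]}$ is a solution with error $C|\tau|^{N+1}$. This follows from (13), (18), (19) and Taylor's theorem.

Compare $Z^{[N]}$ with $Z^\circ$ by Lemma 6, and use (20). We get
$$\Big|\mu(z,\tau)-\sum_{j\le N}\tilde\mu_j(z)\tau^j\Big|\le C\big(e^{-c|z|}+|\tau|^{N+1}\big).$$
Cauchy's estimate on the circle $|\tau|=e^{-c|z|/(N+1)}$ proves the claim, with $c_N=c/(N+1)$. ∎

## 6. Real values of $\mu$ give profiles

**Proposition 8.** *Let $T$ be large enough. Suppose that $z>T$ and $\tau\in(-1,1)$ are real, and that $\mu(z,\tau)$ is real. Then (2), with $\kappa=h=1/z$ and $(\epsilon,\delta)=h^3\tau(\epsilon_1,\delta_1)$, has a monotone profile. It satisfies $Q(0)=e^{\mu(z,\tau)}$ and $|Q(r)|=\rho_0(hr)(1+O(h^2))$, uniformly in $r$.*

*Proof.* Let $M\ge2d$ be a constant, to be fixed in Step 4. We take $z$ large depending on $M$. Constants written $C$ or $C_*$ do not depend on $M$.

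**Step 1: extension to the disc $|\zeta|\le2Mh$.** System (11), with $\phi(0)=\mu$ and regularity at $0$, is equivalent to
$$
\phi=\mu+z\int_0^\zeta\xi,\qquad \xi=z\zeta\int_0^1t^{d-1}(\beta\chi-\phi+G_1)(t\zeta)\,dt,\qquad \chi=\mathcal A(2\phi+G_2).
$$
Use the norm $[\phi]+[\xi]+\frac1{16}[\chi]$, where $[g]=\sup e^{-8z|\zeta|}|g|$. The linear part of the right-hand side has norm at most $3/8$. By (13), the right-hand side is therefore $\frac12$-Lipschitz on the set $\{|Z|_\zeta\le h\}$. This holds both for holomorphic functions on the disc and for continuous functions on a radius.

By Lemma 5 and (20), $Z^\circ$ is a fixed point up to an exponentially small error. Hence there is a holomorphic fixed point $Z$ with
$$
|Z-Z^\circ|_\zeta\le C_Me^{-cz},\qquad |Z|_\zeta\le Ch^2\qquad(|\zeta|\le2Mh). \tag{21}
$$
By uniqueness, $Z$ agrees with $Z^{\rm re}$ on the ray $\arg\zeta=\eta$, and $\phi,\chi$ are even. Since $\mu$ is real, uniqueness also gives $Z(\bar\zeta)=\overline{Z(\zeta)}$.

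**Step 2: extension to the sector $|\arg\zeta|\le\eta$.** Let $\mathcal T_b$ be the closed triangle $\{|\arg\zeta|\le\eta,\ \operatorname{Re}\zeta\le b\}$, including its vertex. Suppose that $Z$ extends holomorphically to a neighbourhood of $\mathcal T_b$, with $|Z|_\zeta\le h$ on $\mathcal T_b$. By Step 1 this holds for $b=Mh$. We claim that
$$
|Z|_\zeta\le C_*h^2\quad\text{on }\mathcal T_b, \tag{22}
$$
with $C_*$ independent of $b$.

By uniqueness for ordinary differential equations, $Z$ equals $Z^{\rm re}$ on the upper edge and the reflection of $Z^{\rm re}$ on the lower edge. So (17) holds on both edges.

In view of (21), it suffices to prove (22) on a vertical cross-section $I$ of $\mathcal T_b$ with $\operatorname{Re}\zeta\ge Mh$. On $I$, the weight $\omega$ is comparable to a constant $\omega_I$. The assumed bound, (11) and (13) give
$$|G|\le Ch^2\omega_I,\qquad |\zeta\chi'|\le Ch\,\omega_I,\qquad|(\beta\chi)'|\le Ch\,\omega_I.$$
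Put $f=\phi-\beta\chi$ and $g_\pm=\xi\pm if$. Since $hf'=\xi-h(\beta\chi)'$, system (11) gives
$$hg_\pm'=\pm ig_\pm-\frac{(d-1)h}\zeta\,\xi+O(h^2\omega_I).$$
Integrate the equation for $g_+$ upward from the lower endpoint of $I$. Integrate the equation for $g_-$ downward from the upper endpoint. In both cases the homogeneous solution decays at the rate $1/h$. Thus $P=\max_\pm\sup_I|g_\pm|$ satisfies
$$P\le Ch^2\omega_I+\frac{d-1}MP.$$
As $M\ge2d$, we obtain $|\xi|+|f|\le Ch^2\omega_I$.

Next, $\zeta\chi'+ka\chi=k(2f+G_2)$ and $\int_I|d\zeta|/|\zeta|\le C$. Gronwall's inequality, started at an endpoint of $I$, gives $|\chi|\le Ch^2$. Since $\phi=f+\beta\chi$ and $\psi=a\chi-2f$, this proves (22).

Take $C_*h<1/2$. Then (22) strictly improves the assumed bound. Away from $0$, system (11) is a regular holomorphic ODE. The local existence theorem therefore continues $Z$, with the assumed bound, past any finite supremum of the permitted values of $b$. Hence $Z$ exists and satisfies (22) on the whole sector.

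**Step 3: the profile.** On the positive real axis, $\rho=\rho_0e^\phi>0$ and $v=v_0e^\psi$ are real and solve (5). Near $0$ they are holomorphic, with $\rho$ even and $v$ odd. By Section 2 they define a smooth radial solution $Q$ of (2), with the asserted value at $0$ and the asserted modulus.

By (12), $\alpha,\theta=O(|y|^{-1})$ and $n=O(|y|^{-2})$ at infinity throughout the sector. Cauchy's estimate in $\zeta$ gives $\alpha_y,\theta_y=O(y^{-2})$ on the real axis. So $X,Y=O(y^{-2})$, and (4) yields
$$y\theta=-1+O(y^{-2}),\qquad y\alpha=-\frac h\sigma+O(y^{-2}).$$
That is, $rQ_r/Q=-1/\sigma-i/\kappa+O(r^{-2})$ for fixed $\kappa$. Integrating gives (3).

**Step 4: monotonicity.** By (9),
$$-\rho_0'/\rho_0\ge c\,\zeta/\langle\zeta\rangle^2\qquad(\zeta>0).$$
By (22) and Cauchy's estimate, $|\phi'|\le Ch^2/\zeta$. Fix $M$ so large that this implies $|\phi'|<-\rho_0'/\rho_0$ for $\zeta\ge Mh$.

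For $0<\zeta\le Mh$, Lemma 5, (21) and Cauchy's estimate give $|\phi''|\le Ch^2$. Hence $|\phi'|\le Ch^2\zeta<-\rho_0'/\rho_0$ there as well. So $\rho'<0$ for all $\zeta>0$. ∎

## 7. Oscillation and proof of Theorem 1

The positivity argument in the next proof is the one behind the Pringsheim–Landau theorem; see [W, Ch. II].

**Lemma 9.** *Let $A$ be holomorphic in a neighbourhood of the closed first quadrant, with $|A(z)|\le Ce^{-c|z|}$ on that quadrant. Suppose that $\operatorname{Im}A$ is not identically zero on $(0,\infty)$. Then $\operatorname{Im}A$ has infinitely many zeros of odd order, $0<x_1<x_2<\cdots\to\infty$, and*
$$\limsup_{j\to\infty}\frac j{x_j}\ge\frac c\pi .$$

*Proof.* The function $\operatorname{Im}A$ is real analytic on $[0,\infty)$, so its zeros are isolated. Suppose the conclusion fails. Then either there are finitely many $x_j$, or $x_j\ge\pi j/c'$ for some $c'\in(0,c)$ and all large $j$. In the finite case take $c'=c/2$.

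Put $\Pi(z)=\prod_j(1-z^2/x_j^2)$. Comparison with the product formula for $\sinh$ gives $|\Pi(z)|\le Ce^{c'|z|}$. For a suitable choice of sign, $B=\pm\Pi A$ satisfies
$$g:=\operatorname{Im}B\ge0\ \text{ on }[0,\infty),\qquad |B(z)|\le Ce^{-c_1|z|},$$
where $c_1=c-c'>0$.

For real $\lambda$ with $|\lambda|<c_1$, rotate the contour in $\int_0^\infty B(x)e^{\lambda x}dx$ to the imaginary axis. Taking imaginary parts gives
$$
\int_0^\infty g(x)e^{\lambda x}\,dx=\Xi(\lambda):=\frac12\int_0^\infty\Big(B(ix)e^{i\lambda x}+\overline{B(ix)}\,e^{-i\lambda x}\Big)dx. \tag{23}
$$
The function $\Xi$ is holomorphic in the strip $|\operatorname{Im}\lambda|<c_1$ and bounded on $\mathbb R$.

Suppose that the left side of (23) converges for all $\lambda<\lambda_0$, where $\lambda_0\ge c_1$. By analyticity, (23) then holds on $(-c_1,\lambda_0)$. The Taylor series of $\Xi$ at $\lambda_0-c_1/2$ has radius of convergence at least $c_1$. Since $g\ge0$, Tonelli's theorem shows that the left side converges for all $\lambda<\lambda_0+c_1/2$.

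By induction, (23) holds for every $\lambda>0$. Its left side therefore stays bounded as $\lambda\to\infty$. This forces $g\equiv0$, a contradiction. ∎

**Proof of Theorem 1.** Fix $(\epsilon_1,\delta_1)$. Consider the real analytic function
$$F(z,\tau)=\operatorname{Im}\mu(z,\tau)=\sum_{j\ge0}\tau^j\operatorname{Im}\mu_j(z),\qquad z>T,\quad -1<\tau<1.$$
By Proposition 8, every solution of
$$
F(z,z^3\lambda)=0 \tag{24}
$$
gives a monotone profile with $\kappa=1/z$ and $(\epsilon,\delta)=\lambda(\epsilon_1,\delta_1)$.

If $F\equiv0$, take $z_j(\lambda)=z_j=T+j$ and $\lambda_j=z_j^{-3}$.

Otherwise, let $N$ be the least index with $\operatorname{Im}\mu_N\not\equiv0$. By analyticity, $\operatorname{Im}\mu_N$ vanishes identically on no subinterval of $(T,\infty)$. Fix $T'>T_N$ and put
$$A(z)=(\mu_N-\tilde\mu_N)(T'+z).$$
This function is holomorphic near the closed first quadrant. By Proposition 7 it decays exponentially there. By Lemma 4, $\operatorname{Im}A(x)=\operatorname{Im}\mu_N(T'+x)$ for $x\ge0$. Lemma 9 therefore gives zeros $z_1<z_2<\cdots\to\infty$ of $\operatorname{Im}\mu_N$, each of odd order, with $\limsup j/z_j>0$.

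Near $(z_j,0)$, the function $\lambda^{-N}F(z,z^3\lambda)$ is real analytic. At $\lambda=0$ it equals $z^{3N}\operatorname{Im}\mu_N(z)$. By the Weierstrass preparation theorem, its zeros are the roots of a real monic polynomial in $z-z_j$ of odd degree, with coefficients analytic in $\lambda$.

These roots are given by finitely many convergent Puiseux series in $\lambda$. For each small $\lambda>0$, at least one root is real. Hence one of the series is real along a sequence $\lambda\downarrow0$, and so it has real coefficients. It defines a continuous real solution $z_j(\lambda)$ of (24) on an interval $[0,\lambda_j)$, with $z_j(0)=z_j$.

In either case, set $\kappa_j(\lambda)=1/z_j(\lambda)$ and $\kappa_j=1/z_j$. Then $\kappa_j\downarrow0$ and $\limsup j\kappa_j>0$. Proposition 8 provides the monotone profiles $Q_{j,\lambda}$ and the formula for their modulus. Finally,
$$Q_{j,\lambda}(0)=\exp\mu\big(z_j(\lambda),\,z_j(\lambda)^3\lambda\big)$$
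is continuous in $\lambda$. This proves (B), and taking $\lambda=0$ proves (A). ∎

## References

[BMR] Y. Bahri, Y. Martel, P. Raphaël, *Self-similar blow-up profiles for slightly supercritical nonlinear Schrödinger equations*, Ann. Henri Poincaré 22 (2021); arXiv:1911.11457.

[BCGS] K. Buck, A. Carballeira, J. Gómez-Serrano, J. Shi, *Blow-up for energy supercritical defocusing nonlinear Schrödinger equations in dimensions three, four and five*, arXiv:2609.23685.

[BCR] C. J. Budd, S. Chen, R. D. Russell, *New self-similar solutions of the nonlinear Schrödinger equation with moving mesh computations*, J. Comput. Phys. 152 (1999).

[CGSS] G. Cao-Labora, J. Gómez-Serrano, J. Shi, G. Staffilani, *A note on the existence of self-similar profiles of the hydrodynamic formulation of the focusing nonlinear Schrödinger equation*, preprint (2025).

[DF] J. Dahne, J.-L. Figueras, *Self-similar singular solutions to the nonlinear Schrödinger and the complex Ginzburg–Landau equations*, arXiv:2410.05480.

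[DSv] J. Dahne, V. Šverák, *Non-uniqueness for the complex Ginzburg–Landau equation*, arXiv:2609.08985.

[DL] R. Donninger, L. Lichtnecker, *Self-similar blowup for mass supercritical Schrödinger equations*, arXiv:2509.16600.

[DS] R. Donninger, B. Schörkhuber, *Self-similar blowup for the cubic Schrödinger equation*, preprint (2024).

[H] E. Hille, *Ordinary Differential Equations in the Complex Domain*, Wiley, 1976.

[KL] N. Kopell, M. Landman, *Spatial structure of the focusing singularity of the nonlinear Schrödinger equation: a geometrical analysis*, SIAM J. Appl. Math. 55 (1995).

[N] A. I. Neishtadt, *The separation of motions in systems with rapidly rotating phase*, J. Appl. Math. Mech. 48 (1984).

[PS] P. Plecháč, V. Šverák, *On self-similar singular solutions of the complex Ginzburg–Landau equation*, Comm. Pure Appl. Math. 54 (2001), 1215–1242.

[R] V. Rottschäfer, *Multi-bump, self-similar, blow-up solutions of the Ginzburg–Landau equation*, Physica D 237 (2008).

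[RK] V. Rottschäfer, T. J. Kaper, *Blowup in the nonlinear Schrödinger equation near critical dimension*, J. Math. Anal. Appl. 268 (2002); *Geometric theory for multi-bump, self-similar, blowup solutions of the cubic nonlinear Schrödinger equation*, Nonlinearity 16 (2003).

[T] W. C. Troy, *Zero-energy self-similar solutions describing singularity formation in the nonlinear Schrödinger equation in dimension N=3*, arXiv:2210.05645.

[W] D. V. Widder, *The Laplace Transform*, Princeton University Press, 1941.

[YRZ] K. Yang, S. Roudenko, Y. Zhao, *Blow-up dynamics in the mass super-critical NLS equations*, arXiv:1811.00914.
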